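\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\nil}{\mathrm{Nil}_3}
\newcommand{\R}{\mathbb{R}}
\newcommand{\h}{\mathbb{H}^2}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rmO}{\mathrm{O}}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\per}{Per}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmintro}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Stable minimal surfaces and half-space theorem]{Stable minimal surfaces of quartic growth, half-space theorem and Killing graphs in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete two-sided stable minimal surface in the Heisenberg group $\nil$ with at most quartic area growth is a vertical plane or an entire graph. This classifies the area-minimizing surfaces of $\nil$. It also gives the strong half-space theorem for two disjoint proper minimal surfaces when one of them has at most quartic area growth, or when they are at positive distance. With no growth assumption, we show that a complete minimal surface transverse to any Killing field is a vertical plane or an entire graph. Finally we extend the first result to constant mean curvature $\frac12$ surfaces in $\h\times\R$.
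\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the global geometry of minimal surfaces in the Riemannian Heisenberg group $\nil$. This space fibers over $\R^2$, the fibers being the orbits of a unit Killing field $\xi$. It contains two basic families of minimal surfaces: the vertical planes, and the entire graphs, which Fern\'andez and Mira \cite{FM} classified by means of holomorphic quadratic differentials. Daniel and Hauswirth \cite{DH} proved that a properly immersed minimal surface lying on one side of a vertical plane is a vertical plane, and that a complete minimal surface transverse to $\xi$ is an entire graph. We extend both theorems.

We begin with the half-space theorem. Abresch and Rosenberg \cite{AR} had obtained one for the surface $x_3=0$, and Daniel, Meeks and Rosenberg \cite{DMR} obtained one for every entire minimal graph; see also Mazet \cite{Maz} for a general theorem about parabolic surfaces. Daniel, Meeks and Rosenberg conjectured that vertical planes and entire graphs account for all pairs of disjoint proper minimal surfaces (see \cite[Conjecture 15.28]{MPT}). We prove this in the following two cases.

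\begin{thmintro}[theorem \ref{strong}]
Let $\Sigma_1$ and $\Sigma_2$ be disjoint properly immersed minimal surfaces in $\nil$.
\begin{itemize}
\item If the area of $\Sigma_1$ in the ambient ball of radius $R$ is $\rmO(R^4)$, then the two surfaces are parallel vertical planes, or entire graphs that differ by a vertical translation.
\item If $\dist(\Sigma_1,\Sigma_2)>0$, then the two surfaces are parallel vertical planes.
\end{itemize}
\end{thmintro}

Nothing is assumed about the growth of $\Sigma_2$. The exponent $4$ is that of the volume growth of $\nil$, so the first case covers every $\Sigma_1$ whose area in unit balls is uniformly bounded. Vertical planes, entire graphs and the horizontal catenoids of \cite{DH} have cubic extrinsic growth.

The proof reduces this statement to the theorems of \cite{DH} and \cite{DMR} through a classification of stable surfaces, which is our main result.

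\begin{thmintro}[theorem \ref{stable}]
Let $\Sigma$ be a complete two-sided stable minimal surface immersed in $\nil$. If the area of its intrinsic ball of radius $R$ is $\rmO(R^4)$, then $\Sigma$ is a vertical plane or an entire graph.
\end{thmintro}

This conclusion was known for parabolic surfaces, by Manzano, P\'erez and Rodr\'\i guez \cite{MPR}, and for surfaces with square integrable angle function, by Manzano and Nelli \cite{MN}. Recently Manzano \cite{Man} showed that only vertical planes occur when the area growth is quadratic. Each of these hypotheses leaves out some entire graphs, for instance $x_3=0$. Ours holds for all of them, so the theorem is a characterization. In particular, \emph{the area-minimizing surfaces of $\nil$ are exactly the vertical planes and the entire minimal graphs} (corollary \ref{minimizing}). For the corresponding sub-Riemannian problem we refer to Hurtado, Ritor\'e and Rosales \cite{HRR}.

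The conjecture of Daniel, Meeks and Rosenberg also predicts that the growth hypothesis in this theorem is unnecessary. We do not prove this, nor the strong half-space theorem in full generality. The next result, however, needs no growth hypothesis.

\begin{thmintro}[see theorem \ref{killing}]
Let $\Sigma$ be a complete minimal surface immersed in $\nil$ and transverse to some Killing field. Then $\Sigma$ is a vertical plane or an entire graph.
\end{thmintro}

For the field $\xi$ this is \cite[Theorem 3.1]{DH}. For all other fields we find the surfaces explicitly. This solves the Bernstein problem for horizontal graphs, which was raised in \cite{MPR} and settled there for parabolic surfaces.

The main theorem rests on a subsolution of the Jacobi equation, built from the angle function and the Abresch--Rosenberg differential. It is a strict subsolution wherever the Gauss map reverses orientation. We insert it in the stability inequality, as Schoen, Simon and Yau \cite{SSY} do with the second fundamental form, and we control the error term by a weak-$L^2$ estimate for the angle function.

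Section \ref{preliminaries} collects the structure equations and the known results we use. In section \ref{graphs} we treat area-minimizing surfaces and Killing graphs, assuming the main theorem. We construct the subsolution in section \ref{subsolution} and prove the main theorem in section \ref{growth}. Section \ref{halfspace} contains the half-space theorem, and section \ref{cmc} the extension to critical constant mean curvature. A lemma on least-area surfaces is postponed to section \ref{appendix}.

\section{Preliminaries}\label{preliminaries}

Surfaces are connected and have no boundary.

\subsection{The Heisenberg group}

We view $\nil$ as $\R^3$ with the metric
$$\rmd x_1^2+\rmd x_2^2+\Big(\rmd x_3+\tfrac12(x_2\rmd x_1-x_1\rmd x_2)\Big)^2,$$
and we set $\pi(x_1,x_2,x_3)=(x_1,x_2)$. A vertical plane is the preimage of a line by $\pi$. An entire graph is a surface that $\pi$ maps diffeomorphically onto $\R^2$. The Killing fields are spanned by
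$$\xi=\partial_3,\quad Z_1=\partial_1+\tfrac{x_2}2\partial_3,\quad Z_2=\partial_2-\tfrac{x_1}2\partial_3,\quad Z_0=x_1\partial_2-x_2\partial_1.$$
Up to an isometry and a constant factor, a non-zero Killing field is $\xi$, $Z_1$, or $Z_0+a\xi$ with $a\in\R$.

For $R\geqslant2$ the box $Q_R=\{|x_1|<R,\ |x_2|<R,\ |x_3|<R^2\}$ lies between the balls of radii $R$ and $CR$ centered at the origin, for a universal $C$. Its volume is $8R^4$, and
\begin{equation}\label{box}
\area(\partial Q_R)=\rmO(R^3).
\end{equation}
On a complete surface we denote by $r$ the intrinsic distance to a fixed point, and we set $D_R=\{r<R\}$. The surface has \emph{at most quartic growth} if $\area(D_R)=\rmO(R^4)$. This holds whenever its area in $Q_R$, counted with multiplicity, is $\rmO(R^4)$.

\begin{thm}[\cite{DH}, \cite{DMR}]\label{known}
Let $\Sigma$ be a properly immersed minimal surface in $\nil$ lying on one side of a surface $M$. If $M$ is a vertical plane, then $\Sigma$ is a vertical plane parallel to $M$. If $M$ is an entire minimal graph, then $\Sigma$ is a vertical translate of $M$.
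\end{thm}

\subsection{Minimal surfaces and the Abresch--Rosenberg differential}

Let $\Sigma$ be a minimal surface with unit normal $N$, shape operator $A$ and Gauss curvature $K$. We set $JX=N\times X$, $\nu=\langle N,\xi\rangle$ and $T=\xi-\nu N$, so that $|T|^2=1-\nu^2$. The compatibility equations of \cite{Dan} give
\begin{equation}\label{structure}
\begin{gathered}
K=\det A+\tfrac14-\nu^2,\qquad \dv A=-\nu T,\\
\nabla_XT=\nu\big(AX-\tfrac12JX\big),\qquad \nabla\nu=-AT-\tfrac12JT.
\end{gathered}
\end{equation}
The Abresch--Rosenberg differential \cite{AR} corresponds to the symmetric traceless operator
$$BX=AX+\tfrac12\big(\langle X,T\rangle JT+\langle X,JT\rangle T\big).$$
We denote its eigenvalues by $\pm b$, with $b\geqslant0$.

\begin{lemma}\label{identities}
We have $\dv JT=\nu$. Either $b\equiv0$, or the zeros of $b$ are isolated and $\Delta\log b=2K$ away from them. Moreover
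\begin{gather}
\big(b+\tfrac12\nu^2\big)^2-|\nabla\nu|^2=\nu^2\big(b-\tfrac12\nu^2-K\big),\label{gradnu}\\
b-\tfrac12\nu^2-K\geqslant\big(b+\tfrac12\nu^2\big)^2.\label{positive}
\end{gather}
In particular $|\nabla\nu|\leqslant b+\frac12\nu^2$.
\end{lemma}

\begin{proof}
From \eqref{structure} and $AJ=-JA$ we get $\dv T=0$, $\dv JT=\nu$ and $\nabla_TJT+\nabla_{JT}T=\nu T$. Hence $\dv B=0$. So $B$ is the real part of a holomorphic quadratic differential, and the assertion on $b$ follows.

Let $m=\langle BT,JT\rangle$. We have $\nabla\nu=-BT-\frac12\nu^2JT$ and $-\det A=b^2-m+\frac14(1-\nu^2)^2$. Therefore
$$|\nabla\nu|^2=(1-\nu^2)\big(b^2+\tfrac14\nu^4\big)+\nu^2m,\qquad b-\tfrac12\nu^2-K=b+b^2+\tfrac14\nu^4-m.$$
These two formulas give \eqref{gradnu}. The second one and $m\leqslant b(1-\nu^2)$ give \eqref{positive}.
\end{proof}

\subsection{Stability}\label{stability}

Since $\mathrm{Ric}(N,N)=\nu^2-\frac12$, the Jacobi operator of $\Sigma$ is
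$$L=\Delta+|A|^2+\mathrm{Ric}(N,N)=\Delta-2K-\nu^2.$$
We have $L\langle Z,N\rangle=0$ for each Killing field $Z$, and in particular $L\nu=0$. The surface is stable if $\int fLf\leqslant0$ for all compactly supported $f$. This is the case when $L$ has a positive solution \cite{FCS}.

By Schoen's estimate \cite{Sch}, $|A|$ is bounded on a complete two-sided stable minimal surface $\Sigma$. Consequently, if $p_n\in\Sigma$ and if $g_n$ are isometries such that $g_n(p_n)$ is bounded, then a subsequence of the pointed surfaces $(g_n(\Sigma),g_n(p_n))$ converges smoothly to a complete two-sided stable minimal surface.

\section{Area-minimizing surfaces and Killing graphs}\label{graphs}

Throughout this section we take theorem \ref{stable} for granted. Its proof, in sections \ref{subsolution} and \ref{growth}, depends only on section \ref{preliminaries}.

\begin{cor}\label{minimizing}
A properly embedded surface in $\nil$ is area-minimizing if and only if it is a vertical plane or an entire minimal graph.
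\end{cor}

\begin{proof}
A properly embedded surface $\Sigma$ separates $\nil$. So, for almost every $R$, $\Sigma\cap Q_R$ has the same boundary as a part of $\partial Q_R$. If $\Sigma$ is area-minimizing, then it is stable and $\area(\Sigma\cap Q_R)=\rmO(R^3)$ by \eqref{box}, so theorem \ref{stable} applies. Conversely, translates of a vertical plane or of an entire minimal graph foliate $\nil$, and the unit normal field of a minimal foliation calibrates its leaves.
\end{proof}

\begin{thm}\label{killing}
Let $\Sigma$ be a complete minimal surface immersed in $\nil$ and transverse to a Killing field $Z$. Then $\Sigma$ is a vertical plane or an entire graph. If $Z$ is not a multiple of $\xi$, then $\Sigma$ is congruent to a vertical plane, to the surface $x_3=0$, or to one of the graphs
\begin{equation}\label{invariant}
x_3=\frac{x_1x_2}2+\lambda\int_0^{x_2}\sqrt{1+s^2}\,\rmd s,\qquad\lambda\in\R.
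\end{equation}
\end{thm}

The graphs \eqref{invariant} are the translation invariant examples of \cite{FMP}. The case $Z=\xi$ of the theorem is \cite[Theorem 3.1]{DH}, so we assume that $Z=Z_0+a\xi$ or $Z=Z_1$.

We orient $\Sigma$ so that $u=\langle Z,N\rangle>0$. Then $\Sigma$ is stable. Suppose that $u(p_n)\to0$, and consider a limit as in section \ref{stability}, with isometries $g_n$ preserving $Z$. On this limit $\langle Z,N\rangle$ is a non-negative Jacobi function with a zero. By the maximum principle, \emph{the limit is everywhere tangent to $Z$}.

\begin{lemma}\label{screw}
If $Z=Z_0+a\xi$, then $\Sigma$ is properly embedded and area-minimizing.
\end{lemma}

\begin{proof}
We first claim that, if $a=0$, then $\Sigma$ is at positive distance from the $x_3$-axis. Otherwise vertical translations produce a limit that passes through the origin and is tangent to $Z_0$. Its tangent plane at the origin is invariant by rotations, hence transverse to the axis. So $\Sigma$ meets the axis, where $u=0$, a contradiction.

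Thus, for every $a$, the function $|Z|^2=|\pi|^2+(a-\frac12|\pi|^2)^2$ has a positive lower bound on $\Sigma$. Let $\mathcal B$ be the space of orbits of $Z$, with the axis removed if $a=0$. It is diffeomorphic to $\R^2$, and the projection $\Pi:\Sigma\to\mathcal B$ satisfies $|\rmd\Pi(X)|\geqslant u|X|/|Z|$ for the quotient metric.

Assume that $u(p_n)\to0$ while $\Pi(p_n)$ stays in a compact set. Using the flow of $Z$ we get a complete stable limit $\Sigma_\infty$ tangent to $Z$. Moving a geodesic orthogonal to $Z$ by this flow, we see that $\Sigma_\infty$ is covered by $\R^2$ with a metric $\rmd s^2+w(s)^2\rmd t^2$, where $w=|Z|$ satisfies $0<c\leqslant w(s)\leqslant C(1+s^2)$. The ball of radius $R$ of this metric lies in $\{|s|\leqslant R,\ |t|\leqslant R/c\}$, so its area is $\rmO(R^4)$.

By theorem \ref{stable}, $\Sigma_\infty$ is a vertical plane or an entire graph. No vertical plane is invariant by the flow of $Z$. An entire graph crosses the axis transversally. This is impossible for $a\neq0$ because $Z=a\xi$ on the axis, and for $a=0$ by the claim.

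So $u$ has a positive lower bound above each compact subset of $\mathcal B$. As $\Sigma$ is complete, paths lift. Hence $\Pi$ is a covering map, and so a diffeomorphism. By the claim, this forces $a\neq0$. Then $\Sigma$ is properly embedded and its images by the flow of $Z$ foliate $\nil$, so it is calibrated.
\end{proof}

We now let $Z=Z_1$. We use the coordinates
$$y_1=\int_0^{x_2}\sqrt{1+s^2}\,\rmd s,\qquad y_2=x_3-\frac{x_1x_2}2,\qquad t=x_1.$$
Then $Z=\partial_t$, and the metric is $\rmd t^2+\rmd x_2^2+(\rmd y_2+x_2\rmd t)^2$. The cylinder over a curve of the $y$-plane has area element $(\rmd y_1^2+\rmd y_2^2)^{1/2}\rmd t$. So the minimal surfaces tangent to $Z$ are the cylinders over straight lines. The map $\Pi=(y_1,y_2):\Sigma\to\R^2$ is a local diffeomorphism.

The next lemma adapts an argument of \cite[Section 3]{DH} and \cite{HRS}; see also \cite{MR}.

\begin{lemma}\label{boundary}
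Let $D^+\subset\R^2$ be an open half-disk with center $q$, and let $\psi:D^+\to\Sigma$ be a continuous section of $\Pi$. If $\psi$ has no continuous extension to $q$, then the same is true at all points of the diameter close to $q$.
\end{lemma}

\begin{proof}
After a Euclidean change of the coordinates $y$, we have $q=0$ and $D^+\subset\{y_2>0\}$. Let $\gamma(s)=\psi(0,s)$. Since $\psi$ does not extend, $\gamma(s)$ has no accumulation point in $\Sigma$ as $s\to0$. Also $u(\gamma(s))\to0$. Otherwise, $|A|$ being bounded, $\Sigma$ would be a graph over disks of fixed radius around some points $\gamma(s_n)$ with $s_n\to0$, and $\psi$ would extend.

Let $s_n\to0$. After translations in $t$, a subsequence of $(\Sigma,\gamma(s_n))$ converges to the cylinder over a line $\ell$ through $q$. Suppose that $\ell\neq\{y_2=0\}$. Then there are paths in $\Sigma$ starting at $\gamma(s_n)$, along which $u\to0$, and whose projections converge in the $C^1$ sense to a segment from $q$ to a point $q'\in D^+$. For large $n$ these projections stay in $D^+$, so the paths lie in $\psi(D^+)$. This gives $u(\psi(q'))=0$, which is absurd. Hence $\ell=\{y_2=0\}$.

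Fix a small $\delta>0$. For small $s$, a neighbourhood of $\gamma(s)$ in $\Sigma$ is therefore a graph $y_2=k(y_1,t)$ over a square of side $2\delta$, with $k\to0$ uniformly as $s\to0$. Transversality means that $k_t\neq0$, so $t$ is monotone along $\gamma$. It is unbounded, since otherwise $\gamma$ would have finite length. Say $t\to+\infty$.

The local graphs fit together into a graph over a half-strip $\{|y_1|<\delta,\ t>t_0\}$, on which $k_t<0$, and $k\to0$ as $t\to+\infty$. Hence $k>0$, and for large $t_0$ this graph lies in $\psi(D^+)$. So $t(\psi(y_1,s))\to+\infty$ as $s\to0$, whenever $|y_1|<\delta$.
\end{proof}

\begin{lemma}\label{translation}
If $Z=Z_1$, then $\area(\Sigma\cap Q_R)=\rmO(R^3)$.
\end{lemma}

\begin{proof}
Consider a triangle in $\R^2$ whose two sides issuing from a vertex $v$ lift to $\Sigma$, starting at the same point. We claim that the triangle lifts. Its image by the homothety of center $v$ and ratio $\theta$ lifts for small $\theta$. Let $\theta_0\leqslant1$ be the supremum of these ratios. The lift is defined on the triangle of ratio $\theta_0$, except perhaps on the side $I$ opposite to $v$. The set of points of $I$ to which it extends is open and contains the endpoints. It is closed by lemma \ref{boundary}. So the closed triangle of ratio $\theta_0$ lifts, and $\theta_0=1$, as claimed.

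Any two points of $\Sigma$ are joined by the lift of a polygonal line, hence, by induction, by the lift of a segment. Thus $\Sigma$ is a graph $t=h(y)$ over a convex open set $\Omega$. The unit normal field of its translates in $t$ is divergence free on $\Omega\times\R$.

Let $\Omega'$ be a compact convex subset of $\Omega$ contained in the rectangle $\{|x_2|\leqslant R,\ |y_2|\leqslant2R^2\}$. This rectangle contains the projection of $Q_R$. By convexity, the Euclidean length of $\partial\Omega'$ is $\rmO(R^2)$. The planes $t=\pm R$ have area element $\rmd x_2\rmd y_2$. So the boundary of $\Omega'\times(-R,R)$ has area $\rmO(R^3)$, uniformly in $\Omega'$. The divergence theorem on the part $\{t<h(y)\}$ of this cylinder gives the same bound for the area of $\Sigma$ inside it. We conclude by exhaustion.
\end{proof}

\begin{proof}[Proof of theorem \ref{killing}]
The first assertion follows from lemmas \ref{screw} and \ref{translation}, corollary \ref{minimizing} and theorem \ref{stable}.

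Assume that $\Sigma$ is an entire graph. The function $v=u/|\nu|$ is positive and satisfies $\dv(\nu^2\nabla v)=0$. Let $\vp$ be compactly supported on $\R^2$. Multiplying the equation by $(\vp\circ\pi)^2/v$, and using $|\nu|\,\rmd A=\rmd x_1\rmd x_2$, we get
$$\int_\Sigma\nu^2|\nabla\log v|^2(\vp\circ\pi)^2\leqslant4\int_\Sigma\nu^2|\nabla(\vp\circ\pi)|^2\leqslant4\int_{\R^2}|\rmd\vp|^2.$$
Since $\R^2$ is parabolic, $v$ is constant. So $\Sigma$ is tangent to $Z-c\xi$ for some $c\in\R$.

If $Z=Z_1$, this field is conjugate to $Z_1$. Then $\Sigma$ is congruent to the cylinder over a line $y_2=\lambda y_1$, which is \eqref{invariant}. If $Z=Z_0+a\xi$, then $c=a$ because $\Sigma$ is transverse to the axis. Then $x_3$ is constant over each circle centered at the origin, hence constant by the maximum principle.
\end{proof}

\section{A subsolution of the Jacobi equation}\label{subsolution}

Let $\Sigma$ be a two-sided minimal surface. We set
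$$E=\max\big(b-\tfrac12\nu^2,0\big),\qquad\sigma=E+\nu^2,\qquad U=\{E>0\}.$$
On $U$ we have $\sigma=b+\frac12\nu^2$. By lemma \ref{identities},
\begin{equation}\label{gradsigma}
|\nabla\nu|\leqslant\sigma\quad\text{on }\Sigma.
\end{equation}
On an entire graph $E$ vanishes. This is a form of the curvature estimate of Cheng and Yau \cite{CY} for the dual surface in Minkowski space (see \cite[Section 2]{Man}). Our aim is to deduce $E\equiv0$ from stability instead.

We put $\beta=\sqrt{2b}$ and define
$$\rho=\frac\sigma\beta=\frac12\Big(\beta+\frac{\nu^2}\beta\Big)\quad\text{on }U,\qquad\rho=|\nu|\quad\text{on }\Sigma\setminus U.$$
Then $\nu^2\leqslant\rho^2\leqslant\sigma$. In the notation of \cite[Section 2]{DH} we have $e^{2\omega}=\nu^2/\beta^2$, and $\rho=|\nu|\cosh\omega$ where $\omega<0$. The function $\rho$ is smooth and positive on $U$, even across the curves $\nu=0$.

\begin{lemma}\label{Lrho}
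On $U$, let $Y=\sigma\nabla\log\beta-\nu\nabla\nu$. Then
\begin{equation}\label{key}
\beta^2\rho L\rho=|Y|^2+E^2(E-K)>0.
\end{equation}
\end{lemma}

\begin{proof}
Let $V=\nabla\log\beta$. From $\Delta\log\beta=K$ and $\Delta\nu=(2K+\nu^2)\nu$ we obtain
\begin{align*}
\beta L\beta&=\beta^2\big(|V|^2-K-\nu^2\big),\\
\beta L(\nu^2/\beta)&=2|\nabla\nu|^2-4\nu\langle\nabla\nu,V\rangle+\nu^2\big(|V|^2+K+\nu^2\big).
\end{align*}
The half-sum of these equalities is
$$\beta L\rho=\sigma|V|^2-2\nu\langle\nabla\nu,V\rangle+|\nabla\nu|^2-E(K+\nu^2).$$
We multiply by $\sigma=\beta\rho$ and complete the square:
$$\beta^2\rho L\rho=|Y|^2+E\big(|\nabla\nu|^2-\sigma(K+\nu^2)\big).$$
By \eqref{gradnu}, $|\nabla\nu|^2=\sigma^2-\nu^2(E-K)$. Since $\sigma-\nu^2=E$, the last bracket equals $E(E-K)$. Finally $E-K\geqslant\sigma^2$ by \eqref{positive}.
\end{proof}

\begin{lemma}\label{Lf}
The function $f=\sqrt{\rho^2+\nu^2}$ satisfies $fLf\geqslant E^4/(4\sigma^2)$ on $U$.
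\end{lemma}

\begin{proof}
Let $X=\nabla\nu-\nu\nabla\log\rho$. Since $L\nu=0$ and $f^2\leqslant2\rho^2$,
\begin{equation}\label{fLf}
fLf=\rho L\rho+\frac{|\rho\nabla\nu-\nu\nabla\rho|^2}{f^2}\geqslant\rho L\rho+\frac12|X|^2.
\end{equation}
We have $\sigma\nabla\log\rho=EV+\nu\nabla\nu$. Hence $\sigma X=E(\nabla\nu-\nu V)$, and so
$$E^2\nabla\nu=\sigma^2X+E\nu Y.$$
Using \eqref{gradnu}, then this equality, then \eqref{key}, we get
\begin{align*}
E^4\sigma^2&=E^4|\nabla\nu|^2+E^4\nu^2(E-K)\\
&\leqslant2\sigma^4|X|^2+2E^2\nu^2\big(|Y|^2+E^2(E-K)\big)\\
&=2\sigma^4|X|^2+2E^2\nu^2\beta^2\rho L\rho.
\end{align*}
As $E\leqslant\sigma$ and $|\nu|\beta\leqslant\sigma$, it follows that $E^4/\sigma^2\leqslant2(|X|^2+\rho L\rho)$. We conclude with \eqref{fLf}.
\end{proof}

From now on $E^4/\sigma^2$ is understood to be $0$ outside $U$.

\begin{prop}\label{inequality}
If $\Sigma$ is stable, then every compactly supported Lipschitz function $\vp$ satisfies
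\begin{equation}\label{star}
\int_\Sigma\frac{E^4}{\sigma^2}\vp^2\leqslant8\int_\Sigma\sigma|\nabla\vp|^2.
\end{equation}
\end{prop}

\begin{proof}
If $b\equiv0$ there is nothing to prove. Otherwise the set $P=\{b=\nu=0\}$ is discrete.

We claim that $\rho$ is positive and locally $C^{1,1}$ on $\Sigma\setminus P$. This is clear in $U$, and also near a zero of $b$ outside $P$, where $\rho=|\nu|$. Near any other point $\beta$ and $|\nu|$ are smooth and positive, and
$$\rho=|\nu|+\frac{\max(\beta-|\nu|,0)^2}{2\beta}.$$
This proves the claim. So $f$ is locally $C^{1,1}$ on $\Sigma\setminus P$. On $\Sigma\setminus(U\cup P)$ we have $\nu\neq0$ and $f=\sqrt2|\nu|$, so $Lf=0$ almost everywhere on this set.

If $\vp$ vanishes near $P$, then stability applied to $f\vp$ gives, after an integration by parts,
$$\int\vp^2fLf\leqslant\int f^2|\nabla\vp|^2.$$
Then \eqref{star} follows from lemma \ref{Lf} and $f^2\leqslant2\sigma$. Since $\sigma$ is locally bounded and points have zero capacity, the general case follows by cutting $\vp$ off near $P$ and using Fatou's lemma.
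\end{proof}

\section{Stable surfaces with quartic area growth}\label{growth}

In this section $\Sigma$ is a complete two-sided stable minimal surface with at most quartic growth. It is not compact: otherwise \eqref{star} with $\vp=1$ and the end of the proof of theorem \ref{stable} below would make it a plane. The letter $C$ denotes constants independent of $R$. We set
$$G(R)=1+\int_{D_R}\frac{E^4}{\sigma^2}.$$
Since $|A|$ is bounded, we have $\sigma\leqslant\sigma_0$ for some constant $\sigma_0\geqslant1$. In particular $G(R)=\rmO(R^4)$.

To estimate the right-hand side of \eqref{star} we integrate the divergence of a field of the form $F(\nu)JT$. Fields of this kind are also used, on closed surfaces, by Espinar and Mira \cite{EM}.

\begin{lemma}\label{mass}
For $R\geqslant2$ we have
$$\int_{D_R}\sigma\leqslant CR^2(\log R)\,G(2R)^{1/2}.$$
\end{lemma}

\begin{proof}
Let $\chi$ be equal to $1$ on $D_R$, to $2-r/R$ on $D_{2R}\setminus D_R$, and to $0$ elsewhere. We consider the measure $\rmd\mu=\chi^4\rmd A$ and the numbers
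$$\alpha=\area(D_{2R}),\qquad\Lambda=\int E\chi^4+\frac4R\int|\nu|\chi^3,\qquad I=\int\sigma^{2/3}\rmd\mu.$$

For $s>0$ let $\nu_s=\max(-s,\min(\nu,s))$. Almost everywhere on $\{|\nu|\geqslant s\}$ we have $\dv(\nu_sJT)=s|\nu|\geqslant s^2$. On $\{|\nu|<s\}$ we have, by \eqref{gradsigma},
$$\dv(\nu_sJT)=\nu^2+\langle\nabla\nu,JT\rangle\geqslant\nu^2-\sigma=-E.$$
We multiply by $\chi^4$ and integrate by parts. Since $|\nu_sJT|\leqslant|\nu|$, we obtain
$$s^2\mu\{|\nu|\geqslant s\}\leqslant\Lambda.$$
We also have $s^2\mu\{E\geqslant s^2\}\leqslant\Lambda$. As $\sigma=E+\nu^2$, it follows that
\begin{equation}\label{weak}
\mu\{\sigma>t\}\leqslant\min(\alpha,4\Lambda/t)\qquad\text{for all }t>0.
\end{equation}
Consequently
$$I\leqslant\frac23\int_0^\infty t^{-1/3}\min(\alpha,4\Lambda/t)\,\rmd t=3\alpha^{1/3}(4\Lambda)^{2/3}.$$

On the other hand, H\"older's inequality and $\nu^2\leqslant\sigma$ give
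$$\int E\chi^4\leqslant G(2R)^{1/4}I^{3/4},\qquad\int|\nu|\chi^3\leqslant\alpha^{1/4}I^{3/4}.$$
Since $\alpha\leqslant CR^4$ and $G\geqslant1$, we deduce that
$$\Lambda\leqslant CG(2R)^{1/4}I^{3/4}\leqslant CG(2R)^{1/4}R\,\Lambda^{1/2},$$
that is, $\Lambda\leqslant CR^2G(2R)^{1/2}$. Finally we integrate \eqref{weak} over $(0,R^{-2})$ and over $(R^{-2},\sigma_0)$:
$$\int_{D_R}\sigma\leqslant\int_0^{\sigma_0}\mu\{\sigma>t\}\,\rmd t\leqslant\frac\alpha{R^2}+4\Lambda\log(\sigma_0R^2).$$
This proves the lemma.
\end{proof}

\begin{prop}\label{vanishing}
We have $E\equiv0$, and so $|\nabla\nu|\leqslant\nu^2$.
\end{prop}

\begin{proof}
Let $R$ be so large that $4R^{4/3}\leqslant R^{3/2}$. Let $\vp_R$ be equal to $1$ on $D_R$, to $4-3\log r/\log R$ on $D_{R^{4/3}}\setminus D_R$, and to $0$ elsewhere. The region $D_{R^{4/3}}\setminus D_R$ is covered by $\rmO(\log R)$ annuli $D_{2s}\setminus D_s$ with $R\leqslant s\leqslant R^{4/3}$. On such an annulus $|\nabla\vp_R|\leqslant3/(s\log R)$. Applying lemma \ref{mass} to each of them, we get
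\begin{equation}\label{energy}
\int\sigma|\nabla\vp_R|^2\leqslant C\,G(R^{3/2})^{1/2}.
\end{equation}

By \eqref{star}, there is then a constant $C_1\geqslant1$ such that $G(R)\leqslant C_1G(R^{3/2})^{1/2}$ for all large $R$. Iterating,
$$G(R)\leqslant C_1^2\,G\big(R^{(3/2)^n}\big)^{1/2^n}\qquad\text{for all }n.$$
The last factor tends to $1$ as $n\to\infty$, because $G$ grows at most polynomially. So $G$ is bounded, and the integrals \eqref{energy} are bounded too.

Let $R_j=2^{2^j}$ and $\eta_n=\frac1n\sum_{j=n+1}^{2n}\vp_{R_j}$. The gradients of the functions $\vp_{R_j}$ have disjoint supports, so $\int\sigma|\nabla\eta_n|^2\leqslant C/n$. Moreover $\eta_n=1$ on $D_{R_n}$. Taking $\vp=\eta_n$ in \eqref{star} and letting $n\to\infty$, we obtain $E\equiv0$. The last assertion follows from \eqref{gradsigma}.
\end{proof}

\begin{thm}\label{stable}
Let $\Sigma$ be a complete two-sided stable minimal surface immersed in $\nil$, with at most quartic growth. Then $\Sigma$ is a vertical plane or an entire graph.
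\end{thm}

\begin{proof}
We have $|\nabla\nu|\leqslant\nu^2$. By Gronwall's lemma, either $\nu\equiv0$ or $\nu$ has no zero. In the first case $\Sigma$ is a complete minimal vertical cylinder, that is, a vertical plane.

In the second case $1/|\nu|$ is $1$-Lipschitz, so $|\nu|\geqslant1/(c+r)$ for some $c>0$. Since $|\rmd\pi(X)|\geqslant|\nu||X|$ for tangent vectors $X$, the projection of any divergent path has infinite length. The flat metric induced by $\pi$ on $\Sigma$ is therefore complete. So $\pi:\Sigma\to\R^2$ is a covering map, hence a diffeomorphism.
\end{proof}

\section{The half-space theorem}\label{halfspace}

Let $\Sigma_1$ and $\Sigma_2$ be disjoint properly immersed minimal surfaces. Following Hoffman and Meeks \cite{HM}, we place a least-area surface between them. What we need in addition is a bound on its area.

Let $\Omega_1$ be the component of $\nil\setminus\Sigma_1$ containing $\Sigma_2$, and $\Omega_2$ the component of $\nil\setminus\Sigma_2$ containing $\Sigma_1$. The set $\nil\setminus\Omega_2$ is connected, contains $\Sigma_2$ and misses $\Sigma_1$, so it lies in $\Omega_1$. We call a set $F$ of locally finite perimeter \emph{admissible} if
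$$\nil\setminus\Omega_2\subset F\subset\Omega_1.$$
For example $\Omega_1$ is admissible, because $\partial\Omega_1\subset\Sigma_1$. The following lemma is proved in section \ref{appendix}.

\begin{lemma}\label{between}
There is a properly embedded two-sided stable minimal surface $M$ such that each $\Sigma_i$ is either equal to $M$ or disjoint from $M$, and such that
$$\area(M\cap Q_R)\leqslant\per(F_0;Q_R)+\area(\partial Q_R)$$
for all $R$ and all admissible sets $F_0$.
\end{lemma}

\begin{thm}\label{strong}
Let $\Sigma_1$ and $\Sigma_2$ be disjoint properly immersed minimal surfaces in $\nil$.
\begin{itemize}
\item[1.] If $\area(\Sigma_1\cap Q_R)=\rmO(R^4)$, then $\Sigma_1$ and $\Sigma_2$ are parallel vertical planes, or entire graphs that differ by a vertical translation.
\item[2.] If $\dist(\Sigma_1,\Sigma_2)>0$, then $\Sigma_1$ and $\Sigma_2$ are parallel vertical planes.
\end{itemize}
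\end{thm}

\begin{proof}
In both cases there is an admissible set $F_0$ with $\per(F_0;Q_R)=\rmO(R^4)$. In case 1 we take $F_0=\Omega_1$.

In case 2 we fix a small $\varepsilon>0$ with $2\varepsilon<\dist(\Sigma_1,\Sigma_2)$, and a maximal subset $\{p_j\}$ of $\Sigma_2$ that is $\varepsilon$-separated in $\nil$. The open balls of radius $2\varepsilon$ centered at the $p_j$ cover $\Sigma_2$ and lie in $\Omega_1$. Let $F_0$ be the union of these balls and of $\nil\setminus\Omega_2$. Its boundary is contained in the union of the corresponding spheres. The concentric balls of radius $\varepsilon/2$ are disjoint, so by volume only $\rmO(R^4)$ of these spheres meet $Q_R$.

The surface $M$ of lemma \ref{between} thus has at most quartic growth. By theorem \ref{stable} it is a vertical plane or an entire graph. Each $\Sigma_i$ equals $M$ or lies on one side of it, so theorem \ref{known} gives the conclusion of item 1 in both cases.

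It remains to see that, if $M$ is an entire graph, then it is at distance zero from its vertical translates. We integrate $\dv JT=\nu$ above a Euclidean disk of radius $R$. The boundary curve has length at most $2\pi R/\inf|\nu|$, so $R\inf|\nu|\leqslant2$. Hence there are points $q_n\in M$ with $\nu(q_n)\to0$. By proposition \ref{vanishing}, $|T-\xi|=|\nu|$ tends to $0$ uniformly on intrinsic balls of any fixed radius about $q_n$. So, for each $c\in\R$, the distance between the images of $q_n$ by the time $c$ flows of $T$ and of $\xi$ tends to $0$. The first point lies on $M$, and the second on its vertical translate by $c$.
\end{proof}

\begin{rem}
A horizontal catenoid is the union of two graphs over a region bounded by two catenaries \cite[Section 5]{DH}. The divergence theorem, used as in lemma \ref{translation}, shows that its area in $Q_R$ is $\rmO(R^3)$. Hence every properly immersed minimal surface of $\nil$ meets every horizontal catenoid.
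\end{rem}

\section{Surfaces with critical constant mean curvature}\label{cmc}

Let $\mathbb E(\kappa,\tau)$, $\kappa<0$, be the simply connected homogeneous space that fibers over the hyperbolic plane of curvature $\kappa$ with bundle curvature $\tau$. Stability still means that $\int fLf\leqslant0$ for all compactly supported $f$. The following statement applies in particular to constant mean curvature $\frac12$ surfaces in $\h\times\R$. The case of quadratic growth is in \cite{Man}.

\begin{thm}
Let $\Sigma$ be a complete two-sided stable surface in $\mathbb E(\kappa,\tau)$ with constant mean curvature $H$, where $4H^2+\kappa=0$. If $\Sigma$ has at most quartic growth, then it is an entire graph or a vertical cylinder over a horocycle.
\end{thm}

\begin{proof}
After scaling we may assume that $H^2+\tau^2=\frac14$. By \cite[Section 5]{Dan} there is a constant $\theta$ such that the metric of $\Sigma$, together with $e^{\theta J}(A-H\,\mathrm{Id})$, $e^{\theta J}T$ and $\nu$, satisfies \eqref{structure}. These data are defined on $\Sigma$ itself, and the Jacobi operator is again $\Delta-2K-\nu^2$. The universal cover of $\Sigma$ is stable and has a minimal sister immersion in $\nil$, so $|A|$ is bounded.

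These are the only facts used to prove proposition \ref{vanishing}. Hence $|\nabla\nu|\leqslant\nu^2$. As in the proof of theorem \ref{stable}, either the projection of $\Sigma$ to the base is a diffeomorphism, or $\nu\equiv0$. In the latter case $\Sigma$ is the cylinder over a complete curve of geodesic curvature $2|H|=\sqrt{-\kappa}$, which is a horocycle.
\end{proof}

\section{Appendix: proof of lemma \ref{between}}\label{appendix}

The use of minimal surfaces as barriers is classical \cite{MY}, \cite{HM}. We give the argument for sets of finite perimeter, for which the area bound is immediate. We use the compactness theorem and the smoothness of perimeter-minimizing boundaries in dimension $3$ (see \cite{Giu}). For such a set $F$, we denote by $\partial F$ the support of its perimeter measure.

\begin{proof}[Proof of lemma \ref{between}]
Minimal surfaces of $\nil$ are analytic. After identifying the points of $\Sigma_i$ that define the same germ of surface, we may therefore assume that the self-intersection set $\Gamma_i$ of $\Sigma_i$ is closed and has zero area. A loop in $\R^3$ transverse to a proper immersion meets it an even number of times. So, near a point of $\Sigma_i\setminus\Gamma_i$, the set $\Omega_i$ contains at most one side of $\Sigma_i$. In particular $\nil\setminus\Omega_i$ has interior points, and every admissible set has non-empty boundary.

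For each $n$ we minimize the perimeter in $\overline{Q_n}$ among the admissible sets that agree with $\Omega_1$ outside $Q_n$. The admissible class is preserved by $L^1_{\mathrm{loc}}$ limits and by cutting and pasting. So a subsequence of the minimizers converges to an admissible set $F$ that minimizes the perimeter among its admissible compact perturbations. Comparison with $(F\setminus Q_R)\cup(F_0\cap Q_R)$ gives
\begin{equation}\label{perimeter}
\per(F;Q_R)\leqslant\per(F_0;Q_R)+\area(\partial Q_R).
\end{equation}

A point of $\partial F$ outside $\Sigma_1\cup\Sigma_2$ lies in $\Omega_1\cap\Omega_2$, where there is no constraint. So $\partial F$ is a smooth minimal surface near such a point.

We claim that $\partial F$ and $\Sigma_1$ coincide, and are embedded, near any point $p\in\partial F\cap\Sigma_1$. Choose a small ball $O\subset\Omega_2$ centered at $p$ in which $\Sigma_1$ consists of $k$ embedded disks through $p$. Each disk is a leaf of a local foliation by its translates. So we may assume that each of its two sides minimizes the perimeter in $O$.

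Let $W$ be either $\Omega_1\cap O$, or an intersection $H=H_1\cap\dots\cap H_k$, where $H_j$ is a side of the $j$-th disk. If $W'$ is a union of components of $W$ and if $F'\subset W$, then
\begin{equation}\label{additive}
\per(F';O)=\per(F'\cap W';O)+\per(F'\setminus W';O).
\end{equation}
Indeed, $\Gamma_1$ has zero area, and each point of $O\setminus\Gamma_1$ has a neighbourhood meeting at most one component of $W$.

Choose $H$ such that $p\in\partial(F\cap H)$, and let $W'=\Omega_1\cap H$. It is a union of components of $H$, and also of $\Omega_1\cap O$. Let $F'\subset O$ agree with $F\cap H$ outside a compact subset of $O$. The set $(F\setminus W')\cup(F'\cap W')$ is admissible, so \eqref{additive} gives
$$\per(F\cap H;O)\leqslant\per(F'\cap W';O)\leqslant\per(F'\cap H;O).$$
Moreover, since $H_j$ is minimizing,
$$\per(F'\cap H_j;O)\leqslant\per(F';O)+\per(H_j;O)-\per(F'\cup H_j;O)\leqslant\per(F';O).$$
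Applying this successively for $j=1,\dots,k$, we get $\per(F'\cap H;O)\leqslant\per(F';O)$.

Thus $F\cap H$ minimizes the perimeter in $O$ without constraint, and its boundary is a smooth minimal surface. This surface passes through $p$ and lies on one side of each of the $k$ disks. By the maximum principle it coincides with each of them near $p$. Hence $k=1$. Then $\Omega_1\cap O=H$ and $F\cap O=F\cap H$, which proves the claim. The same argument, applied to the complement of $F$, works along $\Sigma_2$.

So $\partial F$ is a smooth, properly embedded, two-sided minimal surface, possibly disconnected. Each $\Sigma_i$ is either one of its components or disjoint from it. Let $M$ be any component. Small compactly supported normal deformations of $M$ towards at least one of its sides are admissible. So the second variation of area is non-negative on non-negative functions. It takes the same value on $f$ and on $|f|$, hence $M$ is stable. The area bound follows from \eqref{perimeter}.
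\end{proof}

\end{document}
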